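\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\BS{\mathsf{BS}}
\def\p{\partial}
\let\phi=\varphi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Aspherical manifolds with non-Hopfian fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In connection with Hopf's problem on self-maps of manifolds, it has long been asked whether the fundamental group of a closed aspherical manifold must be Hopfian. We show that the answer is negative in every dimension at least $73$. More precisely, every non-Hopfian group with a finite classifying space is a retract of $\pi_1M$ for a closed aspherical manifold $M$ such that $\pi_1M$ maps onto $\pi_1(M\times Z)$, where $Z$ is another closed aspherical manifold of positive dimension. Scaling endomorphisms of Baumslag-Solitar groups and their relatives supply the input. The resulting self-maps of $M$ have degree zero, so we do not settle Hopf's degree one problem for aspherical manifolds.
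\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

A group is called {\bf Hopfian} if all of its surjective endomorphisms are injective, and a connected space is {\bf aspherical} if its universal cover is contractible. This note is about the following old question: {\it is the fundamental group of every closed aspherical manifold Hopfian?}

The motivation comes from Hopf's problem, which asks whether a degree one self-map of a closed oriented manifold has to be a homotopy equivalence; see \cite[Problem 5.26]{Kirby} and \cite{Hausmann}. Such a map is onto on $\pi_1$, so for an aspherical manifold the Hopf property of $\pi_1$ would be enough. The property does hold in the classical cases. Finitely generated residually finite groups are Hopfian by Mal'cev's theorem, which covers locally symmetric spaces and, by \cite{Hempel} and geometrization, all dimensions up to three. Sela's theorem on torsion-free hyperbolic groups \cite{Sela} covers negative curvature. It is also known that a homotopy domination of a closed manifold over itself is an equivalence; see \cite{Kolo} for this result of Berstein and Ganea and for related problems.

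There is an obvious way to look for a counterexample. The {\bf reflection trick} of Davis \cite{Davis83,DavisBook} realizes any group $B$ with a finite classifying space as a retract of the fundamental group of a closed aspherical manifold, and Mess used it to obtain examples that are not residually finite \cite{Mess}. However, the trick surrounds a thickening of $B$ with mirrors, and an endomorphism of $B$ has no reason to respect them. Composing it with the retraction does give an endomorphism of the large group, but one that misses the mirrors. Our plan is to kill the mirrors anyway, and to recover them from the kernel of the endomorphism.

\begin{theorem}\label{t.general}
Let $B$ be a non-Hopfian group with a finite classifying space. Then there are closed aspherical manifolds $M$ and $Z$, with $\dim Z>0$, such that $B$ is a retract of $\pi_1M$ and there is an epimorphism
$$\pi_1M\longrightarrow \pi_1M\times\pi_1Z\,.$$
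In particular, $\pi_1M$ is not Hopfian. If $B$ has a finite $2$-dimensional classifying space, then we can have $\dim M=73$ and $\dim Z=36$.
\end{theorem}

\begin{corollary}\label{c.examples}
The following objects exist.
\begin{itemize}
\item[(1)] In every dimension $k\geq 73$, a closed aspherical manifold with {\bf non-Hopfian fundamental group}; hence a finitely presented non-Hopfian Poincar\'e duality group of dimension $k$.
\item[(2)] Closed aspherical manifolds $M_0,M_1,\dots$ of {\bf strictly increasing dimensions} whose fundamental groups are all quotients of one another.
\end{itemize}
\end{corollary}

We know of no earlier example of either kind. Manifolds in this paper are piecewise linear.

Our input endomorphisms resemble the device behind the scale-invariant groups of Nekrashevych and Pete \cite{NP}: a scaling map of an Abelian group $H$ that commutes with an action on $H$ extends to the whole affine group, by letting it fix the acting elements. They use it to find finite index copies of $\BS(1,m)$, and of other groups, inside themselves. If the action is only by isomorphisms between finite index subgroups of $H$, the same rule can give an endomorphism that is onto and has a kernel. This is the classical example of Baumslag and Solitar \cite{BS}. Each scaling step then leaves something to spare, and we use this to map a group $D$ onto $D\times P$, for a suitable manifold group $P$. Producing direct factors from such a kernel is an idea of Meier \cite{Meier} and of Baumslag and Miller \cite{BM}; see \cite{CDI} for a recent account and application.

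On the topological side, we replace the reflections in the Davis trick by manifolds with connected boundary. This is a variant of the polyhedral products whose asphericity was studied in \cite{Davis12}. We then glue two products by exchanging base and fibre, as one does for graph manifolds, see e.g.~\cite{FLS}. The point of this gluing is that the mirrors of each piece become conjugate into the fibre group $P$ of the other piece. There they commute with a copy of $D$, which can therefore regenerate them.

The endomorphisms we get factor through a group of small cohomological dimension, so they have degree zero. Thus we remove the expected route to a positive answer to the next question, but we do not answer it.

\begin{question}
Is every degree one self-map of a closed oriented aspherical manifold a homotopy equivalence?
\end{question}

We have not tried to optimize the dimension, but our method uses large products in an essential way.

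\begin{question}
Is there a closed aspherical $4$-manifold with non-Hopfian fundamental group? Is there a non-positively curved example in some dimension?
\end{question}

\section{The general construction}\label{s.general}

Fix a group $B$ with a finite classifying space of dimension $d\geq 2$, a surjective endomorphism $\phi$ of $B$, and an element $s\neq 1$ of $\ker\phi$. Note that $B$ is torsion-free. Fix also an integer $n\geq 4$ such that every finite connected complex of dimension at most $d$ is homotopy equivalent to a compact $n$-manifold with non-empty boundary. Regular neighborhoods in Euclidean space show that $n=2d+1$ will do. For $d=2$ we can take $n=4$, by attaching $1$-handles and $2$-handles to a $4$-ball.

Call a group $W$ {\bf $s$-generated} if there are finitely many homomorphisms $\rho_1,\dots,\rho_r: B\longrightarrow W$ such that $\rho_1(s),\dots,\rho_r(s)$ generate $W$. A conjugate of an element $\rho(s)$ is again of this form. Hence a finitely generated group is $s$-generated as soon as it is the {\it normal} closure of such elements.

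\begin{lemma}\label{l.spare}
If $W$ is $s$-generated, then there is a free product $D=B*\dots*B$ of finitely many copies of $B$ that maps onto $D\times W$.
\end{lemma}

\begin{proof}
Take $\rho_1,\dots,\rho_r$ as in the definition, with $r\geq 1$, and let $D$ have $r$ factors. Send an element $b$ of the $j$th factor to $(\phi(b),\rho_j(b))$, where $\phi(b)$ is again placed in the $j$th factor. The $j$th copy of $s$ goes to $(1,\rho_j(s))$, so the image contains $1\times W$. The image also projects onto $D$, because $\phi$ is onto.
\end{proof}

The topological input is the following proposition, proved in Section~\ref{s.mirrors}. The order of the quantifiers is important: $Z$ is chosen before $D$.

\begin{proposition}\label{pr.blocks}
There is a closed aspherical manifold $Z$ of dimension $3n(n-1)$, with $s$-generated fundamental group, that has the following property. For every group $D$ with a finite classifying space of dimension at most $d$, there is a compact aspherical manifold $X$ with boundary components $Z_1,\dots,Z_m$, $m\geq1$, such that:
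\begin{itemize}
\item[(i)] each $Z_j$ is homeomorphic to $Z$, and $\pi_1Z_j\longrightarrow\pi_1X$ is injective;
\item[(ii)] for suitable paths to the base point, $\pi_1X$ is generated by a copy of $D$ and by the subgroups $P_j:=\pi_1Z_j$;
\item[(iii)] there is a retraction $\pi_1X\longrightarrow D$ that kills every $P_j$.
\end{itemize}
\end{proposition}

We will repeatedly use the following standard fact, which goes back to Whitehead; see \cite{SW}.

\smallskip
\noindent$(*)$ {\it If aspherical complexes are glued along aspherical subcomplexes that are $\pi_1$-injective on both sides, in the pattern of a connected graph, then the result is aspherical. Its fundamental group is that of the corresponding graph of groups, and the pieces are $\pi_1$-injective in it.}
\smallskip

\begin{proof}[Proof of Theorem~\ref{t.general}]
Take $Z$ from Proposition~\ref{pr.blocks} and put $P:=\pi_1Z$. This group is non-trivial, since $Z$ is closed, aspherical and of positive dimension. By Lemma~\ref{l.spare}, there is a free product $D$ of copies of $B$ and an epimorphism
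\begin{equation}\label{e.spare}
D\longrightarrow D\times P\,.
\end{equation}
Let $X$ be the manifold that the proposition gives for this $D$, and identify each $Z_j$ with $Z$, respecting base points. Define
$$
M:=(X\times Z)\cup(Z\times X)\,,
$$
where, for $j=1,\dots,m$, the boundary component $Z_j\times Z$ of the first piece is glued to the boundary component $Z\times Z_j$ of the second by the identity map of $Z\times Z$. Then $M$ is a closed manifold of dimension $6n(n-1)+1$, and it is aspherical by $(*)$. For $n=4$ we get $\dim Z=36$ and $\dim M=73$.

The group $G:=\pi_1M$ is the fundamental group of a graph of groups with two vertices and $m$ edges. Write the vertex groups as $\pi_1X\times P'$ and $P''\times\pi_1X$, where $P'$ and $P''$ are copies of $P$. Let $D',P_j'$ and $D'',P_j''$ be the copies of $D,P_j$ in the first and the second vertex group. Then $G$ is generated by the vertex groups and by stable letters $t_1=1,t_2,\dots,t_m$. The remaining relations say that $t_j$ conjugates $P_j'\times P'$ onto $P''\times P_j''$ by the gluing isomorphism. In particular,
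\begin{equation}\label{e.flip}
P_j'=t_jP''t_j^{-1}\qquad\text{and}\qquad P_j''=t_j^{-1}P't_j\,.
\end{equation}

Consider the free product
$$
\Lambda:=D'*D''*F(t_2,\dots,t_m)\,,
$$
whose last factor is the free group on the indicated letters. Map the two vertex groups onto $D'$ and $D''$ by killing $P'$ and $P''$ and applying the retraction in (iii). This kills all edge groups, so together with $t_j\mapsto t_j$ it defines an epimorphism $\alpha:G\longrightarrow\Lambda$.

In the other direction, use (\ref{e.spare}) to map the free factor $D'$ of $\Lambda$ onto the subgroup $D'\times P'$ of $G$, and the free factor $D''$ onto $P''\times D''$. Together with $t_j\mapsto t_j$, this defines a homomorphism $\beta:\Lambda\longrightarrow G$. Its image contains $D',D'',P',P''$ and the stable letters. By (\ref{e.flip}), it contains all $P_j'$ and $P_j''$. By (ii), it then contains both vertex groups, so $\beta$ is onto.

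Finally, applying (\ref{e.spare}) to the first free factor, we get epimorphisms
$$
\Lambda\longrightarrow (D'\times P)*D''*F(t_2,\dots,t_m)\longrightarrow\Lambda\times P\,.
$$
Preceding these by $\alpha$ and following them by $\beta\times\mathrm{id}$ gives an epimorphism $G\longrightarrow G\times P$. Since $P\neq1$, its first coordinate is a surjective endomorphism of $G$ with non-trivial kernel. Also, $\alpha$ is the identity on $D'$, so $D'$ is a retract of $G$, and hence so is $B$.
\end{proof}

\noindent{\bf Remark.} For a finite group $Q$, precomposition with $\phi$ is an injective self-map of the finite set $\mathrm{Hom}(B,Q)$, hence a bijection. So every homomorphism $B\longrightarrow Q$ kills $s$, and an $s$-generated group has no non-trivial finite quotients. This is why ordinary reflections cannot serve as mirrors in Proposition~\ref{pr.blocks}. We recall that closed aspherical manifolds without proper finite covers were constructed earlier by Belegradek; we will not use his construction.

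\section{The examples}\label{s.examples}

Let $R$ be an integral domain whose additive group is $\Z^k$, and let $p,q\in R$ be non-zero non-units with $pR+qR=R$. Write $a^x$ for the element $x$ of the additive group, viewed multiplicatively, and consider the HNN extension
$$
B_R(p,q):=\bigl\langle\, a^x\ (x\in R),\ t \ \bigm|\ a^xa^y=a^{x+y},\ \ t\,a^{px}\,t^{-1}=a^{qx}\,\bigr\rangle\,.
$$
By $(*)$, it has a finite classifying space of dimension $k+1$, made of a $k$-torus and a cylinder over a $k$-torus. For $R=\Z$ we get the {\bf Baumslag-Solitar groups} $\BS(p,q)$. For $R=\Z[i]$, $p=2-i$ and $q=2+i$, we get one of the groups of Leary and Minasyan \cite{LM}.

Multiplication by any $\ell\in R$ commutes with the partial map $px\mapsto qx$. Hence, as in \cite{NP}, the rule $a^x\mapsto a^{\ell x}$, $t\mapsto t$ defines an endomorphism. The choice $\ell=p$ gives what we need. The argument is that of \cite{BS}, and we include it for completeness.

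\begin{lemma}\label{l.scaling}
The scaling endomorphism $\phi(a^x)=a^{px}$, $\phi(t)=t$ of $B_R(p,q)$ is onto, and $s=[\,t a^1t^{-1},a^1\,]$ is a non-trivial element of its kernel.
\end{lemma}

\begin{proof}
The image contains $t$ and all $a^{px}$, hence all $a^{qx}$. Since $pR+qR=R$, it is the whole group. We have $\phi(s)=[a^q,a^p]=1$. On the other hand, $1$ belongs to neither $pR$ nor $qR$, so $s\neq1$ by Britton's lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.examples}]
Apply Theorem~\ref{t.general} to $\BS(2,3)$, which has a $2$-dimensional classifying space. We get $M$ of dimension $73$. The product of a non-Hopfian group with any group is non-Hopfian, so the products of $M$ with tori prove (1). For (2), take $M_k:=M\times Z^k$. Iterating the epimorphism of the theorem maps $\pi_1M$ onto every $\pi_1M_k$, and each $\pi_1M_k$ projects onto $\pi_1M$.
\end{proof}

\section{Aspherical manifolds from mirrors}\label{s.mirrors}

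It remains to prove Proposition~\ref{pr.blocks}. We describe one construction and then apply it twice. The first application produces a suitable mirror, and the second uses that mirror to produce $Z$ and $X$. All spaces, maps and bundles are piecewise linear, so inclusions of subpolyhedra are cofibrations.

\subsection{The general strategy}

Let $N$ be a compact aspherical $n$-manifold with non-empty boundary. Triangulate $\p N$, and let $L$ be the barycentric subdivision. The {\bf color} of a vertex of $L$ is the dimension of the simplex whose barycenter it is. The colors are $0,\dots,n-1$, and adjacent vertices have different colors. Moreover, $L$ is a {\bf flag complex}: any set of pairwise adjacent vertices spans a simplex.

For a vertex $v$, let the {\bf cell} $C_v$ be the closed star of $v$ in the barycentric subdivision of $L$. For a set $\sigma$ of vertices, put $C_\sigma:=\bigcap_{v\in\sigma}C_v$, with $C_\emptyset:=N$. For non-empty $\sigma$, the set $C_\sigma$ is a ball if $\sigma$ spans a simplex, and is empty otherwise. As in the usual reflection trick \cite[Section 11.1]{DavisBook}, the cells make $N$ a manifold with corners. That is, a point lying in exactly $k$ cells has a neighborhood $[0,\infty)^k\times\R^{n-k}$ in which these cells are the $k$ coordinate faces.

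Choose a set $O$ of vertices of color $n-1$, whose cells will be left open. Let $S$ be the set of all other vertices, and $I$ the set of colors occurring in $S$. For $i\in I$, let $N_i$ be the union of the cells $C_v$ with $v\in S$ of color $i$. It is a disjoint union of balls.

A {\bf mirror} is a compact aspherical manifold $V$ whose boundary $\Sigma$ is non-empty, connected, aspherical and $\pi_1$-injective. Given a mirror, take for each $i\in I$ a bundle $E_i\longrightarrow N$ with fibre $\Sigma$, and fix a trivialization of it over $N_i$. Put
$$
Y_i:=E_i\cup_{N_i\times\Sigma}(N_i\times V)\,.
$$
Let $X$ be the fibre product of the spaces $Y_i$, $i\in I$, over $N$. It contains the fibre product $E$ of the $E_i$, which is a bundle over $N$ with fibre $\Sigma^I$. For $w\in O$, let $Z_w$ be the part of $X$ lying over $C_w$.

For $v\in S$ of color $i$, pick a point $e_v\in E$ over a point $x\in C_v$. Letting the $i$th coordinate of $e_v$ vary in $\{x\}\times V$ gives a copy $V_v\subset X$ of the mirror.

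\begin{lemma}\label{l.mirrors}
{\bf (i)} $X$ is a compact connected manifold of dimension $n+|I|\dim\Sigma$. Its boundary components are the $Z_w$, $w\in O$.\\
{\bf (ii)} The group $\pi_1X$ is generated by the images of $\pi_1E$ and of the groups $\pi_1V_v$, $v\in S$. Here the points $e_v$, and the paths in $E$ joining them to the base point, may be chosen arbitrarily. The same holds for $\pi_1Z_w$, with $E$ restricted to $C_w$ and with $v$ running over the neighbors of $w$.\\
{\bf (iii)} $X$ and all the $Z_w$ are aspherical, and each $Z_w$ is $\pi_1$-injective in $X$.
\end{lemma}

\begin{proof}
(i) Let $\sigma$ be the set of vertices whose cells contain a given point of $N$. Take a neighborhood $[0,\infty)^\sigma\times\R^{n-|\sigma|}$ as above. Each $E_i$ can be trivialized over it, extending the given trivialization on the face belonging to $N_i$, if there is one. The part of $X$ over this neighborhood is then
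$$
\prod_{v\in\sigma\cap S}\Bigl(\bigl([0,\infty)\times\Sigma\bigr)\cup\bigl(\{0\}\times V\bigr)\Bigr)\times[0,\infty)^{\sigma\cap O}\times\R^{n-|\sigma|}\times\Sigma^{|I|-|\sigma\cap S|}\,.
$$
Each factor in the first product is $V$ with an open collar attached, hence a manifold without boundary. Also, $|\sigma\cap O|\leq1$. So $X$ is a manifold whose boundary lies exactly over the disjoint cells $C_w$, $w\in O$. The map $X\longrightarrow N$ is onto and has compact connected fibres, so $X$ and the $Z_w$ are connected.

(ii) For a finite set $T\subset S$ and a subpolyhedron $C\subset N$, let $X_T(C)$ be the part of $X$ over $C$ in which only the cells of $T$ are filled. In other words, the $i$th coordinate must lie in $E_i$ unless the base point lies in a cell $C_v$ with $v\in T$ of color $i$. Let $v\in S\setminus T$ have color $i$, and let a prime indicate that the $i$th factor is omitted from the fibre product. No other cell of color $i$ meets $C_v$, so
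\begin{equation}\label{e.fill}
X_{T\cup\{v\}}(C)=X_T(C)\cup\bigl(X'_T(C\cap C_v)\times V\bigr)\,,
\end{equation}
and the two parts intersect in
\begin{equation}\label{e.locus}
X_T(C\cap C_v)=X'_T(C\cap C_v)\times\Sigma\,.
\end{equation}
Take $C=N$, or take $C=C_w$ and $v$ adjacent to $w$. Then (\ref{e.locus}) is connected. By van Kampen's theorem, filling $C_v$ adds only $\pi_1V_v$ to the generators. Filling the cells one at a time proves (ii).

(iii) Pull everything back to the universal cover $\widetilde N$, which is contractible. We get a covering space $\widetilde X$ of $X$. The lifted complex $\widetilde L$ is again a barycentric subdivision, hence a colored flag complex, and its cells have the same intersection properties as before. For the rest of the proof, vertices, cells and the spaces $X_T(C)$ refer to these lifts. We write $X_T:=X_T(\widetilde N)$.

\smallskip
\noindent{\bf Claim 1.} {\it Let $C\subset C^*$ be subpolyhedra of $\widetilde N$. Suppose that for every $\tau\subset T$, including $\tau=\emptyset$, the sets $C\cap C_\tau$ and $C^*\cap C_\tau$ are both empty or both contractible. Then $X_T(C)\longrightarrow X_T(C^*)$ is a homotopy equivalence.}

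We use induction on $|T|$, allowing any of the factors to be omitted from the fibre product. For $T=\emptyset$ we are restricting a bundle over a contractible base to a contractible subspace, unless both spaces are empty. Suppose that the hypothesis holds for $T\cup\{v\}$. Then it holds for $T$, both for the pair $C\subset C^*$ and for the pair $C\cap C_v\subset C^*\cap C_v$. So the inclusion is a homotopy equivalence on both parts of (\ref{e.fill}) and on their intersection (\ref{e.locus}). The gluing lemma for homotopy equivalences completes the induction.

\smallskip
Now let $v$ be any vertex, and let $T$ consist of neighbors of $v$. By the flag property, a subset $\tau\subset T$ spans a simplex if and only if $\tau\cup\{v\}$ does. Hence Claim~1 shows that
\begin{equation}\label{e.link}
X_T(C_v)\longrightarrow X_T\quad\text{is a homotopy equivalence.}
\end{equation}

\noindent{\bf Claim 2.} {\it For every finite $T$, the space $X_T$ is aspherical, and $X_U$ is $\pi_1$-injective in $X_T$ for all $U\subset T$.}

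We again use induction on $|T|$. The space $X_\emptyset$ is homotopy equivalent to $\Sigma^I$. For $T\neq\emptyset$, pick any $v\in T$. Put $T^-:=T\setminus\{v\}$, and let $T_v$ be the set of neighbors of $v$ in $T^-$. By (\ref{e.fill}), the space $X_T$ is obtained by gluing $X'_{T^-}(C_v)\times V$ to $X_{T^-}$ along
$$
X'_{T^-}(C_v)\times\Sigma=X_{T^-}(C_v)=X_{T_v}(C_v)\,.
$$
By (\ref{e.link}) and the induction hypothesis, this gluing locus is aspherical and $\pi_1$-injective in $X_{T^-}$. Its factor $X'_{T^-}(C_v)$ is then aspherical too. Since $V$ is a mirror, the attached piece is aspherical, and the gluing locus is $\pi_1$-injective in it. By $(*)$, the space $X_T$ is aspherical and $X_{T^-}$ is $\pi_1$-injective in it. As $v$ was arbitrary, the induction hypothesis gives the statement for every $U\subset T$.

\smallskip
Each compact subset of $\widetilde X$ lies in some $X_T$. Thus $\widetilde X$ is aspherical and every $X_T$ is $\pi_1$-injective in it. It follows that $X$ is aspherical. Finally, $Z_w$ lifts homeomorphically to $X_T(C_{\widetilde w})$, where $\widetilde w$ is a lift of $w$ and $T$ is the set of all neighbors of $\widetilde w$. By (\ref{e.link}), this space is aspherical and $\pi_1$-injective in $\widetilde X$, which proves the statements on $Z_w$.
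\end{proof}

\subsection{The proof of Proposition~\ref{pr.blocks}}

We first need a mirror whose fundamental group is $s$-generated. It will be made of knot complements, and a central extension will place their meridians in the normal closure of the copies of $s$.

\begin{lemma}\label{l.central}
There is a central extension $1\longrightarrow\Z^n\longrightarrow\widehat K\longrightarrow K\longrightarrow1$ such that $K$ has a finite classifying space of dimension at most $d$, and $\widehat K$ is $s$-generated.
\end{lemma}

\begin{proof}
Let $A:=B*B$, and view $s$ as an element of the first factor. Choose generators $g_1,\dots,g_k$ of $A$, each a non-trivial element of one of the two factors. We claim that $A$ contains a free subgroup $F$ with a basis
$$
x_1,\dots,x_k,\ y_1,\dots,y_{k+n}\,,
$$
where $x_j$ is conjugate to $g_j$ and every $y_j$ is conjugate to $s$.

Indeed, the Bass-Serre tree of $A$ has infinite valence, so it has finite subtrees with any prescribed numbers of leaves of the two vertex types. Take such a subtree with $2k+n$ leaves, and choose the required conjugates in the stabilizers of distinct leaves. To each leaf $u$, associate the set $\Omega_u$ of vertices whose nearest point in the subtree is $u$. These sets are disjoint. Edge stabilizers are trivial, so every non-trivial element fixing $u$ maps the complement of $\Omega_u$ into $\Omega_u$. The chosen elements have infinite order, and the ping-pong lemma proves the claim.

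Take a second copy $\bar A$ of $A$, with corresponding elements $\bar s,\bar x_j,\bar y_j$. Let $\mu_1,\dots,\mu_n$ be a basis of $\Z^n$. Define $\widehat K$ as the amalgamated product of $A\times\Z^n$ and $\bar A\times\Z^n$ over $F\times\Z^n$, where the two copies of $\Z^n$ are identified and
$$
x_j=\bar y_j\,,\quad y_j=\bar x_j\quad(1\leq j\leq k)\,,\qquad y_{k+i}=\bar y_{k+i}\,\mu_i\quad(1\leq i\leq n)\,.
$$
The subgroup $\Z^n$ is central, and the quotient is an amalgam $K=A*_F\bar A$. Since $F$ is free and $d\geq2$, a double mapping cylinder gives a finite classifying space for $K$ of dimension at most $d$, by $(*)$.

If we kill $s$ and $\bar s$ in $\widehat K$, then all $y_j$ and $\bar y_j$ die. By the displayed relations, so do all $x_j$, $\bar x_j$ and $\mu_i$, and hence all generators of $A$ and $\bar A$. So the finitely generated group $\widehat K$ is the normal closure of $s$ and $\bar s$.
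\end{proof}

\begin{lemma}\label{l.mirror}
There is a mirror of dimension $3n$ whose fundamental group is $s$-generated.
\end{lemma}

\begin{proof}
Let $N$ be a compact aspherical $n$-manifold with boundary and with $\pi_1N=K$. The extension in Lemma~\ref{l.central} is classified by an element of $H^2(K;\Z^n)=H^2(N;\Z)^n$. So there are $n$ oriented circle bundles over $N$ whose fibre product has fundamental group $\widehat K$, with the $n$ fibres representing $\mu_1,\dots,\mu_n$. We index these bundles by the $n$ colors.

The exterior of the trefoil knot is a mirror. Its boundary is the product of a meridian and a longitude, and its fundamental group is the normal closure of the meridian. For each color $i$, let $E_i$ be the product of the $i$th circle bundle with $S^1$. Trivialize it over $N_i$ so that the fibre of the circle bundle is the meridian and the extra circle is the longitude. Apply Lemma~\ref{l.mirrors} with $O$ consisting of a single vertex, so that all $n$ colors occur in $S$. The result is a compact aspherical manifold of dimension $n+2n$, whose boundary is connected, aspherical and $\pi_1$-injective. In other words, it is a mirror.

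By part (ii) of that lemma, its fundamental group is generated by the images of $\pi_1E=\widehat K\times\Z^n$ and of the knot groups. The normal closure of the image of $\widehat K$ contains all the meridians, hence all the knot groups. It therefore contains the longitudes, which generate the factor $\Z^n$. So it is the whole group, which is thus $s$-generated.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.blocks}]
Let $V$ be the mirror given by Lemma~\ref{l.mirror}, and $\Sigma:=\p V$. Given $D$, choose a compact aspherical $n$-manifold $N$ with boundary and with $\pi_1N=D$. Apply Lemma~\ref{l.mirrors} with this mirror, with product bundles $E_i=N\times\Sigma$, and with $O$ consisting of {\it all} vertices of color $n-1$. Then $I=\{0,\dots,n-2\}$. We get a compact aspherical manifold $X$ with aspherical and $\pi_1$-injective boundary components $Z_w$, $w\in O$.

A vertex $w\in O$ is the barycenter of a top-dimensional simplex $\Delta$ of $\p N$. The cell $C_w$ lies inside $\Delta$. Its intersections with the other cells, together with their colors, are determined by the second barycentric subdivision of $\Delta$ alone. Hence all the $Z_w$ are homeomorphic to one closed aspherical manifold $Z$, which depends on $n$ and $V$ but not on $D$. Its dimension is
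$$
(n-1)+(n-1)(3n-1)=3n(n-1)\,.
$$
This proves (i).

By Lemma~\ref{l.mirrors}~(ii), the group $\pi_1Z$ is generated by images of $\pi_1(\Sigma^I)$ and of copies of $\pi_1V$. Every color in $I$ occurs among the neighbors of $w$, so each factor of $\Sigma^I$ is, up to homotopy, the boundary of one of these copies of $V$. Thus $\pi_1Z$ is the normal closure of finitely many images of $\pi_1V$, and it is $s$-generated.

Fix a point $z\in\Sigma^I$, and identify $N$ with $N\times\{z\}\subset E\subset X$. This is a section of the projection $X\longrightarrow N$, so the projection induces a retraction $\pi_1X\longrightarrow D$. It kills each $\pi_1Z_w$, because $Z_w$ projects into the ball $C_w$. This proves (iii).

For (ii), join each $Z_w$ to the base point by a path in the section. We have $\pi_1E=D\times\pi_1(\Sigma^I)$, and the second factor lies in the image of every $\pi_1Z_w$. Each simplex of $\p N$ is a face of a top-dimensional one, so each $v\in S$ has a neighbor $w\in O$. Choose $e_v$ in the section over $C_v\cap C_w$. Join it to the base point by going inside $C_w$ to the base point of $Z_w$, and then along the path chosen for $Z_w$. Then $V_v\subset Z_w$, and the image of $\pi_1V_v$ lies in that of $\pi_1Z_w$. By Lemma~\ref{l.mirrors}~(ii), the groups $D$ and $\pi_1Z_w$, $w\in O$, generate $\pi_1X$.
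\end{proof}

\end{document}
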